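\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\cs}{\mathbb{C}}
\newcommand{\qs}{\mathbb{Q}}
\newcommand{\rs}{\mathbb{R}}
\newcommand{\zs}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\alg}{^{\rm alg}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Solutions of first-order iterative equations are\\
algebraic, hypertranscendental or modular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider power series $G(x)$ that satisfy a polynomial equation
$P(x,G(x),G(\xi(x)))=0$, where $\xi$ is an algebraic series of valuation at
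least $2$. This covers the equation of knight walks in a quadrant, the
non-linear Mahler equations of order one, and the equations of compound
means. We first list five families of transcendental solutions that satisfy
an algebraic differential equation. All of them come from elliptic curves.
Then we prove that there are no others. In particular, when $\xi(x)=x^p$,
a solution is either hypertranscendental or an algebraic function of $x$ and
of the modular invariant $j(x)$. The proof combines algebraic differential
forms, Hodge theory and harmonic maps.
\end{abstract}

\section{Introduction}

Equations that relate a power series to its composition with another series
are common in enumeration, in transcendence theory and in complex dynamics. A
typical instance comes from lattice walks. Bousquet-M\'elou and
Petkov\v sek~\cite{BMP} showed that quadrant walks with steps $(2,-1)$ and
$(-1,2)$ are governed by an equation
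\begin{equation}\label{knight}
G(x)+G(\xi(x))=A(x),
\end{equation}
where $A$ and $\xi=x^2+\cdots$ are algebraic, and proved that their
generating function is not D-finite. They pointed out that the solutions of
such equations had not been classified. The stronger property of
hypertranscendence was known only for special substitutions, such as
$\xi(x)=x^p$~\cite{LvdP,Mahler30,Nishioka}.

Much more is known today. Adamczewski, Dreyfus and Hardouin~\cite{ADH} proved
that a series satisfying a linear equation of any order, with rational
coefficients and $\xi(x)=x^p$, is rational or hypertranscendental. Di Vizio,
Fernandes and Mishna~\cite{DFM} treated first-order linear equations in which
$\xi$ is a rational function. On the non-linear side, the conjugacies between
rational maps were classified by Ritt~\cite{Ritt} and by Becker and
Bergweiler~\cite{BB}; see also Casale~\cite{Casale}. When $\xi(x)=O(x^2)$,
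these results suggest that every solution is algebraic or hypertranscendental.

Two classical examples show that this cannot hold in general. The first is the
complete elliptic integral ${\bf K}(x)$, which is D-finite and transcendental,
and satisfies Landen's identity
\begin{equation}\label{landen}
{\bf K}(x)=(1+\xi(x))\,{\bf K}(\xi(x)),\qquad
\xi(x)=\frac{1-\sqrt{1-x^2}}{1+\sqrt{1-x^2}}.
\end{equation}
The second is the modular invariant $j(x)=1/x+744+\cdots$, which satisfies a
differential equation of order $3$ and is algebraically related to $j(x^p)$.
It led Mahler~\cite{Mahler69} to propose the study of the equations
$P(x,G(x),G(x^p))=0$. All these examples have the form
\begin{equation}\label{main}
P\big(x,G(x),G(\xi(x))\big)=0,
\end{equation}
where $P$ is a non-zero polynomial and $\xi$ is an algebraic series of
valuation at least $2$.

In this paper we determine all the differentially algebraic solutions
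of~\eqref{main}, with no further assumption on $P$ or $\xi$.
Section~\ref{sec-suff} describes five transcendental families. One is that of
$j$. For the substitution~\eqref{landen}, the other four correspond to the
quantities classically computed with the arithmetic-geometric mean: the nome,
the integral ${\bf K}$, the ratio ${\bf E}/{\bf K}$, and the values
${\rm sn}(c\,{\bf K})$ of Jacobi's sine. Section~\ref{sec-main} contains our
main result: {\em every other solution of~\eqref{main} is algebraic or
hypertranscendental.} In Section~\ref{sec-link} we show that there is no
exception for Equation~\eqref{knight}, and we give applications to unlabelled
trees and to compound means.

Several ideas in the proof are borrowed. The use of K\"ahler differentials
follows Ax~\cite{Ax}. The forms $\omega_i$ below are a Godbillon--Vey
sequence, and the bound on its length is Lie's, used for rational maps
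in~\cite{Casale}. The use of Jouanolou's theorem in
Section~\ref{sec-fol} is due to Hrushovski (see~\cite{FM}). Playing complex
harmonic maps against $\ell$-adic ones is the method of Corlette and
Simpson~\cite{CS}. It replaces here Margulis's commensurator criterion, which
does not apply because our monodromy groups are not known in advance to be
discrete. The link between Schwarzian equations and modular correspondences
was explored on examples in~\cite{AM}.

\bigskip
We now fix some terminology. A series is {\em D-algebraic\/} if it satisfies a
non-trivial polynomial differential equation over $\cs(x)$, and
{\em hypertranscendental\/} otherwise. Throughout, $\xi\in\cs[[x]]$ is
algebraic, of valuation $p\ge2$. We fix a {\em B\"ottcher function\/} of
$\xi$, that is, a series $q=q(x)$ of valuation $1$ such that
$q(\xi(x))=q(x)^p$. We regard every series in $x$ as an element of the
algebraically closed field $\PP=\bigcup_N\cs((q^{1/N}))$. Composition with
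$\xi$ then becomes the automorphism $\sigma:q^r\mapsto q^{pr}$. We write
$\partial$, or a prime, for $d/dx$, and put
$$\delta=q\frac{d}{dq},\qquad w=\delta x,\qquad u=w'/w .$$
Thus $\delta=w\partial$, and
\begin{equation}\label{rules}
\delta\sigma=p\,\sigma\delta,\qquad \partial\sigma=\xi'\sigma\partial,\qquad
\sigma w=\xi'w/p,\qquad \xi'\sigma u=u+\xi''/\xi'.
\end{equation}
The algebraic closure in $\PP$ of a subfield $F$ is denoted by $F\alg$, and
$K=\cs(x)\alg$. Two series $f$ and $g$ are {\em equivalent\/} if
$K(f)\alg=K(g)\alg$. A transcendental series $G$ satisfies an equation of the
form~\eqref{main} if and only if it is equivalent to $\sigma G$. This
property, like D-algebraicity, depends only on the equivalence class of $G$.

\section{A sufficient condition for D-algebraicity}\label{sec-suff}

Let $E_2,E_4,E_6\in1+q\,\cs[[q]]$ be the usual Eisenstein series, evaluated at
the B\"ottcher function, and let $j=1728E_4^3/(E_4^3-E_6^2)$. For
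$b\in\cs\setminus\{0,1\}$, let
$$\wp_b=\frac1{12}+\frac b{(1-b)^2}
+\sum_{m\ge1}\frac{m\,(b^m+b^{-m}-2)\,q^m}{1-q^m}$$
be the normalized Weierstrass function. We call $\xi$ {\em toric\/} if
$q\in K$, and {\em modular\/} if $j\in K$. For instance, $x^p$ is toric and
Landen's substitution is modular.

\begin{Theorem}\label{thm-suff}
Each of the following series is transcendental, D-algebraic, and satisfies an
equation of the form~\eqref{main}:
\begin{itemize}
\item[\rm(a)] $j$, when $\xi$ is toric;
\item[\rm(b)] $q$, when $\xi$ is modular;
\item[\rm(c)] $E_4$, when $\xi$ is modular;
\item[\rm(d)] $E_2E_4/E_6$, when $\xi$ is modular;
\item[\rm(e)] $\wp_bE_4/E_6$, when $\xi$ is modular and $b$ is not a root of
unity.
\end{itemize}
\end{Theorem}

\begin{proof}
This only collects classical facts. The field $\cs(q,E_2,E_4,E_6)$ is stable
under $\delta$ by Ramanujan's equations, and its four generators are
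algebraically independent~\cite{Mahler69b}. In all cases $x$ is algebraic over
it. Hence the series (a)--(d) are transcendental and D-algebraic. The modular
equation relates $j$ and $\sigma j$, and $\sigma q=q^p$. The series
$\sigma E_4$, $\sigma E_6$ and $p\,\sigma E_2-E_2$ are modular forms of level
$p$, and a quotient of two forms of equal weight is algebraic over $\cs(j)$.
So the series (c) and (d) satisfy first-order linear $\sigma$-equations
over~$K$.

When $\xi$ is modular, let $\EE$ be an elliptic curve over $K$ with invariant
$j$. Over $\PP$ it is the Tate curve, so that $\EE(\PP)=\PP^*/q^{\zs}$. The
series (e) is the abscissa of the point $b$ in a Weierstrass model over $K$.
The natural map
\begin{equation}\label{isog}
\PP^*/q^{p\zs}\longrightarrow\PP^*/q^{\zs}
\end{equation}
is an isogeny from $\sigma\EE$ to $\EE$ that sends $b$ to $b$. This gives the
functional equation. The elliptic logarithm of $b$ is a constant multiple of a
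period, so it satisfies the Picard--Fuchs equation. This is a second-order
algebraic differential equation for the abscissa (Picard's case of
Painlev\'e~VI). By Manin's theorem of the kernel~\cite{Manin}, its only
solutions in $\EE(K)$ are torsion points.
\end{proof}

\noindent{\bf Note.} Assume that $\xi$ is modular. From
$\delta j=-jE_6/E_4$ and $3\,\delta E_4=E_2E_4-E_6$ we get
$w\in K\,E_6/E_4$, $w^2\in K E_4$ and $u\in K+E_2/(6w)$. Hence (c) is the
class of $w$, and (d) is the class of $u$.

\section{The other transcendental solutions are hypertranscendental}
\label{sec-main}

\subsection{The main result}

\begin{Theorem}\label{thm-main}
Let $\xi\in\cs[[x]]$ be algebraic, of valuation $p\ge2$. Let
$G\in\cs((x))$ satisfy $P(x,G(x),G(\xi(x)))=0$ for some non-zero polynomial
$P$. Then $G$ is algebraic, or hypertranscendental, or equivalent to one of
the series {\rm(a)--(e)} of Theorem~\ref{thm-suff}.
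\end{Theorem}

We shall attach to $x$ and $G$ some differential forms that are eigenvectors
of $\sigma$. If $G$ is D-algebraic, only finitely many of them are non-zero,
and their exterior derivatives leave very few possibilities. The next four
subsections provide what is needed to identify these possibilities. The
theorem is proved in Section~\ref{sec-proof}.

\subsection{Eigenforms}

A {\em $\sigma$-field\/} is an algebraically closed field $F$, with
$\cs\subset F\subset\PP$, of finite transcendence degree over $\cs$ and such
that $\sigma F=F$. A {\em model\/} of $F$ is a smooth affine complex variety
whose function field is a subfield of $F$. A vector is {\em $\sigma$-finite\/}
if it is killed by a non-zero element of $\cs[\sigma]$.

By a {\em form\/} we mean an element of the space $\Omega_{\PP/\cs}$ of
K\"ahler differentials. These are purely algebraic objects: elements of $\PP$
are algebraically independent if and only if their differentials are linearly
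independent over $\PP$. In particular, $df=f'dx$ only when $f\in K$. Both
$\sigma$ and $\delta$ act on forms, the latter as a Lie derivative, and both
commute with $d$. We write $\eta(\delta)$ for the value of the form $\eta$ on
the derivation $\delta$. An {\em eigenform\/} is a form with
$\sigma\eta=\lambda\eta$ for some $\lambda\in\cs^*$. By~\eqref{rules},
$\delta\eta$ is then an eigenform with eigenvalue $\lambda/p$.

\begin{Lemma}\label{lem-basic}
{\rm(i)} The $\sigma$-finite elements of $\PP$ are the constants. In
particular, $\xi'\sigma s=s$ implies $s=0$.

{\rm(ii)} Non-zero eigenforms with distinct eigenvalues are linearly
independent over $\PP$. Any eigenform in their span is a constant multiple of
one of them.

{\rm(iii)} For $a\in\PP^*$, there exist $h\in\PP^*$ and $\lambda\in\cs^*$ such
that $\sigma h=ah/\lambda$.
\end{Lemma}

\begin{proof}
(i) If $g\neq0$ has no constant term, the series $\sigma^ig$ have distinct
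valuations. For the second statement, note that $\sigma(sw)=sw/p$.
(ii) Write an eigenform as $\sum c_i\eta_i$, where the $\eta_i$ are
independent eigenforms. Each $c_i$ is $\sigma$-finite, hence constant, and it
vanishes unless the two eigenvalues agree. Both claims follow by induction.
(iii) Write $a=\lambda q^r(1+\epsilon)$, with $\epsilon$ of positive
valuation, and take $h=q^{r/(p-1)}\prod_{i\ge0}(1+\sigma^i\epsilon)^{-1}$.
\end{proof}

\begin{Proposition}\label{prop-closed}
A closed eigenform defined over a $\sigma$-field is a constant multiple of
$dq/q$. In particular, it is zero if its eigenvalue is $1$, or if it vanishes
on $\delta$.
\end{Proposition}

\begin{proof}
Let $\eta$ be the form and $F$ the field. The space of closed forms over $F$
modulo exact forms is the direct limit of the spaces $H^1(U,\qs)\otimes\cs$,
where $U$ runs over the models of $F$. The action of $\sigma$ on it is defined
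over $\qs$. The smallest rational subspace whose complexification contains the
class $[\eta]$ is finite-dimensional and $\sigma$-stable. Hence
$\pi(\sigma)[\eta]=0$ for some non-zero $\pi\in\qs[T]$.

Let $\eta$ be regular on $U$, and let $W$ be the kernel of $\pi(\sigma)$ on
$H^1(U,\qs)$. It is a mixed Hodge substructure. So there are a semi-abelian
variety $\mathcal A$ and a morphism $z:U\to\mathcal A$ with
$W=z^*H^1(\mathcal A,\qs)$~\cite[III, 10.1]{Hodge}. Let $\zeta$ be the
pull-back of an invariant form on $\mathcal A$. Logarithmic forms inject into
cohomology~\cite[II, 3.2.14]{Hodge}, so $\pi(\sigma)\zeta=0$. Then
$\zeta(\delta)$ is $\sigma$-finite, hence constant.

Now regard $z$ as a point of $\mathcal A$ over some $\cs((q^{1/N}))$. Since
$\mathcal A$ is an extension of a proper variety by a torus, we can write
$z=\chi(q^{1/N})\,z_0$, where $\chi$ is a cocharacter of the torus and $z_0$
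is a point over $\cs[[q^{1/N}]]$. The logarithmic $\delta$-derivative of $z_0$
is constant and vanishes at $q=0$. So $z_0$ is constant, and $z$ factors
through a translate of $\chi$. Therefore $\eta=c\,dq/q+dg$ with $c\in\cs$ and
$g\in F$. The form $dg$ is $\sigma$-finite, hence so is $g$, and $dg=0$.
\end{proof}

\subsection{The B\"ottcher function}\label{sec-bott}

In this subsection only, $K$ is any $\sigma$-field of transcendence degree
$1$, $x$ is any non-constant element of $K$, and $\xi=\sigma x$. The
rules~\eqref{rules} still hold. We shall need two known results.

\smallskip\noindent
{\bf (K)} (Katz~\cite[Thm.~13.0]{Katz}) Take a connection on a curve, defined
over a finitely generated subring of $\cs$. If its $\ell$-curvature is
nilpotent for almost all primes $\ell$, then it has regular singularities and
quasi-unipotent local monodromies.

\smallskip\noindent
{\bf (H)} (\cite{Corlette,CS,GS,JZ}) Let $X$ be a smooth complex algebraic
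curve, and let $k$ be $\cs$ or a finite extension of $\qs_\ell$. Let
$\rho:\pi_1(X)\to\PGL_2(k)$ be Zariski dense, with quasi-unipotent local
monodromies. Then there is a $\rho$-equivariant harmonic map of finite energy
from the universal cover of $X$ to hyperbolic $3$-space (if $k=\cs$) or to the
Bruhat--Tits tree (otherwise). Its Hopf differential is a holomorphic
quadratic differential on $X$. If $k=\cs$, the map is unique. In the case of a
tree, the Hopf differential is independent of the map, and it vanishes only if
the map is constant, in which case $\rho$ is bounded.

\smallskip\noindent
The uniqueness statements hold because the distance between two such maps is
subharmonic on $X$, with finite Dirichlet integral, and is therefore constant.

\begin{Proposition}\label{prop-riccati}
Let $\partial$ and $\sigma$ be extended to a derivation and an automorphism of
a rational function field $K(y)$, with $\partial\sigma=\xi'\sigma\partial$.
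Assume that $y$ satisfies a Riccati equation over $K$ that has no solution in
$K\cup\{\infty\}$. Then $j\in K$, and $\sigma$ fixes a place of $K(y)/K$.
\end{Proposition}

\begin{proof}
The element $\sigma y$ is a M\"obius transform of $y$. Choose a curve $X$,
model of $K$, on which this transformation and the Riccati equation are
regular. We may assume that $\cs(X)\subset\cs((q^{1/N}))$ and that $\cs(X)$
contains an element $s$ of valuation $1/N$. Then $s$ is a local parameter at a
point $x_0$, which we may take to be a puncture. As $\sigma s$ is an algebraic
series in $s$ of valuation $p$, B\"ottcher's theorem shows that $q^{1/N}$ is a
holomorphic coordinate at $x_0$. Write $q=\exp(2\pi i\tau)$.

Let $Z$ be a curve with function field $\cs(X)\cdot\sigma\cs(X)$, small enough
for the inclusion and $\sigma$ to define maps $p_1,p_2:Z\to X$. The Riccati
equation defines a flat bundle of projective lines on $X$, whose pull-backs by
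$p_1$ and $p_2$ are isomorphic. Near $x_0$, one branch of $p_2p_1^{-1}$ is
$\tau\mapsto p\tau$.

\smallskip
{\em The singularities are regular.} Reduce the adjoint connection, of rank
$3$, modulo a prime ideal of large characteristic $\ell$. Write the
coefficients of the characteristic polynomial of its $\ell$-curvature as
$g_i\,(ds/s)^{\otimes\ell i}$, for $i=1,2,3$. Their two pull-backs agree, so
$g_i=(p+O(s))^{\ell i}\,\sigma g_i$. If $g_i\ne0$, this forces $g_i$ to have
valuation $0$, and then $p^i\equiv1$ modulo $\ell$. So $g_i=0$ when
$\ell>p^3$, and (K) applies. The differential Galois group over $K$ is
connected and fixes no point of the projective line, so it is $\PGL_2$. Hence
the monodromy representation $\rho$ is Zariski dense.

Let $T$ be the local monodromy at $x_0$. The isomorphism
$p_1^*\rho\simeq p_2^*\rho$ is given near $x_0$ by an element $g$ with
$gTg^{-1}=T^p$. Each conjugate $\rho^\iota$, for $\iota\in{\rm Aut}(\cs)$, is
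also Zariski dense with quasi-unipotent local monodromies, and satisfies
$p_1^*\rho^\iota\simeq p_2^*\rho^\iota$.

\smallskip
{\em The Hopf differentials vanish.} Comparing Fourier coefficients gives the
following fact.
\begin{quote}
$(*)$ An $N$-periodic holomorphic function $\psi$ on a half-plane
${\rm Im}\,\tau>R$ that satisfies $\psi(p\tau)=\mu\psi(\tau)+\nu$, with
constants $\mu\ne0$ and $\nu$, is constant.
\end{quote}
Taking $\mu=p^{-2}$ and $\nu=0$, we see that a holomorphic quadratic
differential on $X$ with equal pull-backs to $Z$ is zero. Harmonic maps of
finite energy pull back to such maps. So, by uniqueness on $Z$, the Hopf
differential of every $\rho^\iota$ vanishes. Likewise, if $\rho$ is defined
over a number field, then it is bounded at every finite place.

\smallskip
{\em The complex harmonic maps.} Assume that the harmonic map of $\rho$ is not
constant. It is then a branched minimal immersion. The $(2,0)$-part of its
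second fundamental form is holomorphic by Codazzi's equation, and extends
across the branch points since it is locally bounded. Its two pull-backs
agree, so it vanishes too. Thus the image lies in a hyperbolic plane. After a
conjugation, $\rho$ and $g$ are in $\PSL_2(\rs)$, and the map is a holomorphic
function $t$ with values in the upper half-plane. Near $x_0$,
$$t(\tau+N)=T\,t(\tau),\qquad t(p\tau)=g\,t(\tau).$$

If $T$ had finite order, $t$ would be holomorphic at $0$ in some root of $q$.
The second identity would then make the order of $t-t(0)$ equal to $p$ times
itself. So $T$ is parabolic. We may assume that $Tt=t\pm N$, and then
$gt=pt+\nu$ with $\nu$ real. By $(*)$, the function $t\mp\tau$ is the real
constant $\nu/(1-p)$. Since ${\rm Im}\,t>0$, a last conjugation gives
\begin{equation}\label{normal}
t=\tau,\qquad Tt=t+N,\qquad gt=pt .
\end{equation}
The same argument applies to each $\rho^\iota$.

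\smallskip
{\em The monodromy is arithmetic.} Suppose that $T$ has finite order. Then the
harmonic maps of all the $\rho^\iota$ are constant, so all the $\rho^\iota$
are unitary. The adjoint traces of $\rho$ are therefore algebraic, and $\rho$
is conjugate to a representation over a number field. By boundedness at the
finite places, the traces are integers of this field, with all conjugates in
$[-1,3]$. So they take finitely many values, which contradicts Zariski density.

Hence $T$ is parabolic, and no $\rho^\iota$ is unitary. Normalize $\rho$
by~\eqref{normal}. Then $T$ and $g$ are fixed by $\iota$, and their common
centralizer is trivial. So $\rho^\iota$ is already normalized. Both $\rho$ and
$\rho^\iota$ are thus the monodromy of the germ $\tau$, and $\rho=\rho^\iota$.
This shows that $\rho$ takes its values in $\PGL_2(\qs)$. Its image is
finitely generated and bounded at every prime, so a subgroup of finite index
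lies in $\PSL_2(\zs)$.

It follows that $j(q)$ is single-valued on a finite cover of $X$. It is
meromorphic at the punctures by the big Picard theorem, applied to a modular
curve of level at least $3$. Thus $j\in K$. Finally, as the singularities are
regular, our flat bundle is algebraically isomorphic, on a finite cover, to
the projectivized Gauss--Manin connection of an elliptic curve with invariant
$j$~\cite{Deligne}. The section defined by $t$ is the Hodge line, so it is
algebraic. Its two pull-backs agree, which means that $\sigma$ fixes the
corresponding place.
\end{proof}

Define $\omega_0=dx/w$ and $\omega_i=\delta^i\omega_0$. By~\eqref{rules},
$\omega_i$ is an eigenform with eigenvalue $p^{1-i}$. With $R=u'+u^2/2$, a
direct calculation gives
\begin{equation}\label{omegas}
\omega_1=\frac{dw}w-u\,dx,\quad \omega_2=w\,(du-u'dx),\quad
\omega_3=w^2(dR-R'dx),\quad d\omega_0=\omega_0\wedge\omega_1 .
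\end{equation}
The forms $\omega_0,\dots,\omega_i$ have the same span as
$dx,\dots,d\delta^ix$.

\begin{Proposition}\label{prop-bott}
Assume that the $\omega_i$ span a finite-dimensional space, that is, that
$\cs(x,\delta x,\delta^2x,\dots)$ has finite transcendence degree. Then
$\omega_3=0$. Moreover, either $K=\cs(q)\alg$ and $\omega_1=0$, or
$K=\cs(j)\alg$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem-basic}, there is an $m\ge1$ such that
$\omega_0,\dots,\omega_{m-1}$ are independent and $\omega_m=0$. Applying
$\delta^m$ to the last identity of~\eqref{omegas} gives
$\sum_i\binom mi\omega_i\wedge\omega_{m+1-i}=0$. If $m\ge4$, the coefficient
of $\omega_2\wedge\omega_{m-1}$ in this sum is $m(m-3)/2\ne0$. So $m\le3$.

If $m=1$, then $\omega_0$ is closed, and $q\in K$ by
Proposition~\ref{prop-closed}. If $m=2$, then
$d\omega_1=\omega_0\wedge\omega_2=0$, and the same proposition gives the
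contradiction $\omega_1=0$.

If $m=3$, then $u\notin K$ and $R\in K$. So $u$ satisfies the Riccati equation
$u'=R-u^2/2$, of which $\infty$ is not a solution. This equation has at most
two solutions in $K$, since the cross-ratio of four solutions is constant.
They are permuted by the map $y\mapsto\xi'\sigma y-\xi''/\xi'$. If there were
any, their average $\bar y$ would satisfy $\xi'\sigma(u-\bar y)=u-\bar y$,
whence $u=\bar y\in K$. So there are none, and $j\in K$ by
Proposition~\ref{prop-riccati}.
\end{proof}

\subsection{Invariant derivations}\label{sec-fol}

\begin{Proposition}\label{prop-fol}
Let $L\supset K$ be a $\sigma$-field of transcendence degree $2$ over $\cs$.
Let $D$ be a derivation of $L$ that extends $\partial|_K$ and satisfies
$D\sigma=\xi'\sigma D$. If the field of constants of $D$ is $\cs$, then
$L=K(u)\alg$.
\end{Proposition}

\begin{proof}
We may replace $\sigma$ by one of its powers. Let $L_1=K(X)$ be a $D$-stable
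subfield of $L$, where $X$ is a smooth projective curve over $K$. For
instance, take $L_1=K(f,Df)$ with $f\notin K$. A {\em pole\/} of $D$ on such a
curve is a point whose local ring is not $D$-stable.

\smallskip
{\em Step 1: there is a $D$-stable subfield $L_0=K(X_0)$ of $L_1$, where $X_0$
is a curve of genus at most $1$, such that $\sigma L_0=L_0$ or $D$ has no pole
on $X_0$.}

Assume first that $D$ has no new constant in $K(X\times X)$. By the
Darboux--Jouanolou theorem (see~\cite{FM}), a rational vector field with no
rational first integral has finitely many invariant hypersurfaces. So
$X\times X$ contains finitely many $D$-invariant curves, and there are
finitely many $K$-embeddings $L_1\to L$ that commute with $D$. Let $\Gamma$ be
the group of $K$-automorphisms of $L$ that commute with $D$, and let $L_0$ be
its fixed field. The elements of $L_1$ have finite orbits, so $L_0\ne K$.
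Since $\Gamma$ contains ${\rm Gal}(L/L_1)$, we have $L_0\subset L_1$. Since
$\sigma$ normalizes $\Gamma$, we have $\sigma L_0=L_0$.

Assume now that $K(X\times X)$ has a new constant. Let $\mathbb U$ be a
universal differential extension of $K$. Then $\mathbb U(X)$ has a constant
outside $\mathbb U$. The subfield generated by $\mathbb U$ and all the
constants is the function field of a quotient of $X_{\mathbb U}$. This
quotient comes from a curve over the constants of $\mathbb U$, so $D$ has no
pole on it. The equivalence relation that defines it is stable under the
differential automorphisms of $\mathbb U/K$, whose fixed field is $K$. Hence
the quotient descends to a curve $X_0$ over $K$.

In both cases the moduli of $X_0$ lie in $\cs$, as they are fixed by $\sigma$
or killed by $\partial$. Suppose that the genus is at least $2$, and write
$X_0=Y_K$ with $Y$ defined over $\cs$. In the first case, a power of $\sigma$
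fixes $\cs(Y)$, because ${\rm Aut}(X_0)={\rm Aut}(Y)$ is finite. In the second
case, $D$ kills $\cs(Y)$, because $X_0$ has no non-zero regular vector field.
Both conclusions are impossible.

\smallskip
{\em Step 2: some non-zero $\omega\in\Omega_{L/K}$ satisfies
$\sigma\omega\in K\omega$.}

It is enough to find $\omega\ne0$ with $D\omega\in K\omega$. Indeed, if the
$K$-line with this property is unique, it is $\sigma$-stable. If it is not,
the ratio of two such forms is an element $g\notin K$ with $Dg/g\in K$. Then
$D(dg/g)=0$, and the forms killed by $D$ make up a $\sigma$-stable
$\cs$-line.

If $X_0$ has genus $1$, its regular differential has one of the two required
properties. So let $L_0=K(y)$. If $D$ has poles, they are permuted by
$\sigma$. A power of $\sigma$ fixes one of them. We move it to infinity and
take $\omega=dy$. If $D$ has no pole, then $y$ satisfies a Riccati equation.
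If this equation has a solution in $K\cup\{\infty\}$, we move it to infinity,
and then $D(dy)\in K\,dy$.

Otherwise, embed $K(y,\sigma y)$ in a Picard--Vessiot extension of $K$. This
is possible because both generators satisfy Riccati equations and there are no
new constants. The Galois group is connected. The stabilizer of $y$ is
parabolic, hence connected too. So $K(y)$ is algebraically closed in this
extension, an argument that also applies to $K(\sigma y)$. Therefore
$K(\sigma y)=K(y)$. Proposition~\ref{prop-riccati} provides a place fixed by
$\sigma$. We move it to infinity and take $\omega=dy$.

\smallskip
{\em Step 3.} Write $\sigma\omega=a\omega$ with $a\in K$, and
$D\omega=r\omega$ with $r\in L$. Then
\begin{equation}\label{req}
\xi'\sigma r=r+a'/a .
\end{equation}
We claim that $r\notin K$. Suppose that $r\in K$, and choose $h$ with
$\sigma h=ah/\lambda$. The form $r\,dx-dh/h$ is closed, fixed by $\sigma$, and
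defined over the $\sigma$-field $K(h)\alg$. It vanishes by
Proposition~\ref{prop-closed}, so $h\in K$ and $h'=rh$. After dividing
$\omega$ by $h$, we have $D\omega=0$ and $\sigma\omega=\lambda\omega$. Let
$\eta\in\Omega_{L/\cs}$ be the lift of $\omega$ that vanishes on $D$. Then
$\sigma\eta=\lambda\eta$ and $D\eta=0$. So the contraction of $d\eta$ with $D$
is zero, which in dimension $2$ means that $d\eta=0$. Hence $\eta=c\,dq/q$
with $c\neq0$, and $q$ is a new constant of $D$. This contradiction proves the
claim.

By~\eqref{req}, the non-zero form $dr\in\Omega_{L/K}$ satisfies
$\sigma(dr)=dr/\xi'$. We can thus start again with $\omega=dr$ and
$a=1/\xi'$. The new coefficient $\tilde r$ lies in $L\setminus K$ and
satisfies $\xi'\sigma\tilde r=\tilde r-\xi''/\xi'$. By~\eqref{rules} and
Lemma~\ref{lem-basic}, $\tilde r=-u$.
\end{proof}

\subsection{Cohomology with coefficients}\label{sec-coh}

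In this subsection $K=\cs(j)\alg$, and $\EE$ is the elliptic curve of
Section~\ref{sec-suff}. Let $V=H^1_{\rm dR}(\EE/K)$, with its Gauss--Manin
connection $\nabla$, and let $\VV$ be the corresponding rational local system.
Through the isogeny~\eqref{isog}, $\sigma$ acts on $V$ and on the points of
$\EE$. Let $e\in V\otimes\PP$ be the class of the canonical differential of
the Tate curve. Then~\cite[App.~1]{Katz2}
\begin{equation}\label{tate}
\sigma e=e,\qquad \nabla_\delta^2e=0,\qquad \omega_\EE:=w^{1/2}e\in V .
\end{equation}

Fix $k\ge1$. For a $\sigma$-field $F\supset K$, let $H(F)$ be the space of
closed $\Sym^kV$-valued forms over $F$ modulo exact ones. It is the direct
limit of the spaces $H^1(U,\Sym^k\VV)\otimes\cs$ over the models of
$F$~\cite{Deligne}. The transition maps, and the map $H(K)\to H(F)$, are
injective. When $k=1$, a point $z\in\EE(F)$ has a rational class
$\cl(z)\in H(F)$, which is a component of the class of the divisor $(z)-(0)$.
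The map $\cl$ commutes with $\sigma$ up to a rational factor. Its kernel is
the torsion subgroup, by Kummer theory and the Lang--N\'eron theorem.

\begin{Lemma}\label{lem-HK}
The space $H(K)$ contains no non-zero $\sigma$-finite vector.
\end{Lemma}

\begin{proof}
It suffices to exclude eigenvectors. Let $X$ be a smooth projective complex
curve with $\cs(X)\subset K$, over which $\EE$ is semistable. Let $\LL$ be the
Hodge bundle, and let $S\subset X$ be a finite set containing the cusps. The
space $H^1(X\setminus S,\Sym^k\VV)\otimes\cs$ is computed by the logarithmic
de Rham complex. As $\deg\LL>0$, the graded complexes for the Hodge filtration
have cohomology in degree $1$ only. The resulting graded pieces are
$$H^0\big(\LL^k\otimes\Omega(\log S)\big),\qquad
H^0(\mathcal T_i)\quad(1\le i\le k),\qquad H^1(\LL^{-k}),$$
where each $\mathcal T_i$ is a twist of the cokernel of the Kodaira--Spencer
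map $\LL^2\to\Omega(\log S)$. This is a torsion sheaf with no cusp in its
support. Pull-back to a cover is injective on each piece. So an eigenvector of
$H(K)$ yields an eigenvector in the direct limit of one of the pieces.

In the first piece, it has the form $g\,e^k\omega_0$, with
$g\in w^{1+k/2}K$. By Lemma~\ref{lem-basic}, $g$ is constant. Hence $g=0$,
because $w\notin K$.

Serre duality and the Petersson product identify the last piece with the
complex conjugate of $H^0(\LL^k\otimes\Omega)$. This identification commutes
with pull-backs, and with isogenies up to a scalar. So we are back to the
first case.

In a middle piece, the eigenvector has a finite non-empty support
$\Sigma\subset X$, which contains no cusp. A section of $\mathcal T_i$ is a
collection of polar parts, so its pull-back to a cover is supported on the
full preimage of $\Sigma$. Hence, for each $m$, the two maps to $X$ from the
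curve with function field $\cs(X)\cdot\sigma^m\cs(X)$ give the same preimage
of $\Sigma$. The minimal polynomial of $\sigma^mj$ over $\cs(X)$ divides the
modular polynomial of level $p^m$, and has degree at least
$p^m/[\cs(X):\cs(j)]$. At a point of $\Sigma$, all its roots lie in the finite
set $j(\Sigma)$. The multiplicity of each root is at most the number of
isogenies of degree $p^m$ between two fixed elliptic curves. This number is
$O(p^{m/2})$, since the degree is a positive definite form of rank at most
$2$. We get a contradiction for large~$m$.
\end{proof}

\begin{Proposition}\label{prop-HF}
If $H(F)$ contains a non-zero $\sigma$-finite vector, then $k=1$, and this
vector is a linear combination of classes $\cl(b)$, where the $b$ are
constants of $\cs^*$ that define points of $\EE(F)$.
\end{Proposition}

\begin{proof}
As in Proposition~\ref{prop-closed}, the vector lies in $W\otimes\cs$, where
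$W$ is the kernel of some $\pi(\sigma)$ on some $H^1(U,\Sym^k\VV)$, with
$0\neq\pi\in\qs[T]$. This cohomology group is a direct factor of
$H^{k+1}(\EE_U^k,\qs)$. It thus carries a functorial mixed Hodge structure, of
which $W$ is a substructure.

We may assume that $U$ is a fibration over a model of $K$, with connected
fibres. Let $U_0$ be a fibre. The kernel of the restriction to $U_0$ lies in
$H(K)$. By Lemma~\ref{lem-HK}, $W$ therefore injects into the monodromy
invariants of $H^1(U_0,\qs)\otimes\Sym^k\VV_0$. As $\Sym^k\VV$ is absolutely
irreducible, we obtain an injection of mixed Hodge structures
$$W\otimes(\Sym^k\VV_0)^\vee\hookrightarrow H^1(U_0,\qs).$$
The only possible Hodge types on the right are $(1,0)$, $(0,1)$ and $(1,1)$.
Each type of $W$ produces $k+1$ distinct types of equal weight on the left. So
$k=1$, and $W$ has type $(1,1)$.

By Lefschetz's theorem on $(1,1)$-classes, $W$ is spanned by classes $\cl(z)$
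with $z\in\EE(F)$. For each of them, the image of $z$ in $\EE(F)\otimes\qs$ is
killed by a non-zero polynomial in $\sigma$. Represent $z$ by
$b\,q^r(1+\epsilon)\in\PP^*$, with $\epsilon$ of positive valuation. Then
$\log(1+\epsilon)$ is $\sigma$-finite, so $\epsilon=0$. Thus $z$ equals $b$ up
to torsion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}\label{sec-proof}

Assume that $G$ is transcendental and D-algebraic. Then $L=K(G)\alg$ is a
$\sigma$-field. Let $n\ge1$ be the transcendence degree of
$K(G,G',G'',\dots)$ over $K$.

If $n=1$, then $L$ is stable under $\partial$, and $L=K(u)\alg$ by
Proposition~\ref{prop-fol}. The field $L(w)$ is then stable under $\delta$, so
Proposition~\ref{prop-bott} applies. Since $u\notin K$, the series $\xi$ is
modular, and we are in case (d). From now on, $n\ge2$.

\medskip\noindent
{\bf The structure equations.} The form $dG-G'dx$ spans the line of
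$\PP\,dx+\PP\,dG$ that vanishes on $\delta$. So $\sigma$ multiplies it by some
$a$, and $a\in L^*$. Choose $h$ with $\sigma h=ah/\lambda$, and set
$$\theta_0=(dG-G'dx)/h,\qquad\theta_i=\delta^i\theta_0 .$$
Then $\theta_i$ is an eigenform with eigenvalue $\lambda p^{-i}$, and it
vanishes on $\delta$. The forms $\theta_0,\dots,\theta_i$ have the same span
as the forms $dG^{(m)}-G^{(m+1)}dx$ with $m\le i$. By Lemma~\ref{lem-basic},
$\theta_0,\dots,\theta_{n-1}$ are independent and $\theta_n=0$. Let $\Theta$
be their span. A direct calculation gives
\begin{equation}\label{dtheta0}
d\theta_0=\alpha\wedge\theta_0+\omega_0\wedge\theta_1,\qquad
\alpha=-\frac{dh}h+\frac{h'}h\,dx+g\,\theta_0,
\end{equation}
where $g\in\PP$ is arbitrary. These are all the forms $\alpha$ that satisfy
the first identity. Write $\alpha_i=\delta^i\alpha$. Applying $\delta^i$, we
get
\begin{equation}\label{dtheta}
d\theta_i=\sum_{m=0}^i\binom im
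\big(\alpha_m\wedge\theta_{i-m}+\omega_m\wedge\theta_{i+1-m}\big).
\end{equation}
Differentiating~\eqref{dtheta0} gives
$(d\alpha-\omega_0\wedge\alpha_1)\wedge\theta_0=0$. As
$d\omega_1=\omega_0\wedge\omega_2$, there is a form $\beta$ such that, for
every constant $\kappa$,
\begin{equation}\label{dalpha}
d(\alpha+\kappa\omega_1)
=\omega_0\wedge\delta(\alpha+\kappa\omega_1)+\beta\wedge\theta_0 .
\end{equation}

\medskip\noindent
{\bf The series $\xi$ is toric or modular.} For $i=n$,
Equation~\eqref{dtheta} reads
\begin{equation}\label{top}
\sum_{m=1}^n\left(\binom nm\alpha_m+\binom n{m+1}\omega_{m+1}\right)
\wedge\theta_{n-m}=0 .
\end{equation}
By Cartan's lemma, each coefficient lies in $\Theta$. The first two give
$$\alpha_1+\tfrac{n-1}2\,\omega_2\in\Theta,\qquad
\alpha_2+\tfrac{n-2}3\,\omega_3\in\Theta .$$
Apply $\delta$ to the first relation and subtract the second. This gives
$\omega_3\in\Theta$, so Proposition~\ref{prop-bott} applies. Thus
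$\omega_3=0$, and $\xi$ is toric or modular.

Let $F$ be the algebraic closure of the field generated over $\cs$ by $x$,
$G$, $h$ and all their $\delta$-derivatives. The forms $\omega_i$, $\theta_i$,
$\alpha_i$ span a finite-dimensional space, which contains the differentials
of these generators. So $F$ is a $\sigma$-field.

\medskip\noindent
{\bf The choice of $\alpha$.} Let $\gamma=\alpha+\frac{n-1}2\omega_1$, so that
$\delta\gamma\in\Theta$. Since
$\delta(g\theta_0)=(\delta g)\theta_0+g\theta_1$, there is a unique $g$ for
which $\delta\gamma$ has no component on $\theta_1$, and it lies in $F$. We
make this choice. By uniqueness, $\sigma\alpha=\alpha$. So
$\delta\gamma=c\,\theta_s$, with $c\in\cs$, $0\le s<n$ and $s\ne1$.
Equation~\eqref{top} becomes
$$c\sum_{m=1}^n\binom nm\theta_{s+m-1}\wedge\theta_{n-m}=0 .$$
If $s\ne n-1$, the coefficient of $\theta_s\wedge\theta_{n-1}$ is
$c\,(n-\binom ns)$, which forces $c=0$. So either $c=0$, or $s=n-1\ge2$.

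Consider the case $c\neq0$. Then $\lambda=p^{n-2}$ and $\alpha_2=0$. Apply
$\delta$ to~\eqref{dalpha} with $\kappa=(n-1)/2$, and compare
with~\eqref{dtheta} for $i=n-1$. Modulo $\theta_0$ and $\theta_1$, we obtain
\begin{equation}\label{special}
\big(\alpha+(n-2)\omega_1-(n-1)c\,\theta_{n-2}\big)\wedge\theta_{n-1}
-\tfrac{n-1}2\,\omega_2\wedge\theta_{n-2}\equiv0 .
\end{equation}

{\em If $c\neq0$ and $n=3$,} this shows that $\gamma\in\Theta$, so that
$\gamma=c\,\theta_1$. Modulo $dx$ and $dG$, this identity reads
$-d(h/w)\equiv c\,dG'$. Hence $G'+h/(cw)\in L$. Let $D$ be the derivation of
$L$ such that $Dx=1$ and $DG=G'+h/(cw)$. As $\lambda=p$, we have
$\xi'\sigma(h/w)=ah/w$, and therefore
$$D(\sigma G)=(\sigma G)'+\frac{ah}{cw}=\xi'\sigma(DG).$$
Thus $D\sigma=\xi'\sigma D$. If $D$ has no new constant,
Proposition~\ref{prop-fol} puts us in case (d). Otherwise its constants form a
$\sigma$-field of transcendence degree $1$, distinct from $K$ and contained in
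$F$. By Proposition~\ref{prop-bott}, this field and $K$ are $\cs(q)\alg$ and
$\cs(j)\alg$, in some order. We are then in case (a) or (b). This subcase is
finished.

{\em If $c\neq0$ and $n\ge4$,} Cartan's lemma applied to~\eqref{special} shows
that $\omega_2$ and $\alpha+(n-2)\omega_1$ lie in $\Theta$. Comparing
eigenvalues, we get
$$\omega_2=c_2\theta_{n-1},\qquad\alpha+(n-2)\omega_1=c_1\theta_{n-2},$$
with constants $c_1$ and $c_2$. Applying $\delta$ to the second identity gives
$c_1=c+\frac{n-3}2c_2$, while~\eqref{special} gives
$c_1=(n-1)(c-c_2/2)$. Hence $c_2=c$ and $c_1=\frac{n-1}2c$. In particular,
$\delta(\gamma-\omega_1)=0$.

\medskip\noindent
{\bf The remaining cases.} Put $k=n-1$ if $c=0$, and $k=n-3$ if $c\ne0$ and
$n\ge4$. Let $\kappa=k/2$ and $\eta=\alpha+\kappa\omega_1$. In both cases,
$k\ge1$, $\sigma\eta=\eta$ and $\delta\eta=0$. We claim that $\eta$ is closed.

By~\eqref{dalpha}, $d\eta=\beta\wedge\theta_0$. Applying $\delta$ gives
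$\delta\beta\wedge\theta_0+\beta\wedge\theta_1=0$. So
$d\eta=\mu\,\theta_1\wedge\theta_0$ for some $\mu\in\PP$, and
$\delta\mu\,\theta_1\wedge\theta_0+\mu\,\theta_2\wedge\theta_0=0$. If
$n\ge3$, then $\mu=0$. If $n=2$ and $\mu\ne0$, then $\mu$ is constant, and
$\lambda^2=p$ by $\sigma$-invariance. Moreover,
$0=d(\theta_1\wedge\theta_0)=2\eta\wedge\theta_1\wedge\theta_0$, so that
$\eta\in\Theta$. Since neither $\lambda$ nor $\lambda/p$ equals $1$, we get
$\eta=0$, which contradicts $\mu\ne0$. The claim is proved.

Proposition~\ref{prop-closed} now gives $\eta=0$. Hence
$\alpha=-\kappa\omega_1$, and $\theta_{k+1}=\varepsilon\omega_1$, where
$\varepsilon=0$ if $c=0$ and $\varepsilon=1/c$ otherwise.
Equation~\eqref{dtheta} becomes
\begin{equation}\label{MC}
d\theta_i=\omega_0\wedge\theta_{i+1}+(i-\kappa)\,\omega_1\wedge\theta_i
+\tfrac{i(i-1-k)}2\,\omega_2\wedge\theta_{i-1}.
\end{equation}
If $\xi$ were toric, we would have $\omega_1=\omega_2=0$. Then $\theta_{n-1}$
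would be a non-zero closed eigenform vanishing on $\delta$, which is
impossible. So $\xi$ is modular.

We now use the notation of Section~\ref{sec-coh}. The vectors
$v_i=\nabla_\delta^i(e^k)$, for $0\le i\le k$, form a basis of
$\Sym^kV\otimes F$, with $\sigma v_i=p^{-i}v_i$, and $v_{k+1}=0$. Since
$w^\kappa v_0$ is defined over $K$, we have
$\nabla v_0=\omega_0v_1-\kappa\omega_1v_0$. Applying $\delta^i$ gives
\begin{equation}\label{GM}
\nabla v_i=\omega_0v_{i+1}+(i-\kappa)\,\omega_1v_i
+\tfrac{i(i-1-k)}2\,\omega_2v_{i-1}.
\end{equation}
Consider the $\Sym^kV$-valued form
$$\Phi=\sum_{i=0}^k(-1)^i\theta_i\,v_{k-i}
-\frac{(-1)^k\varepsilon}{1+\kappa}\,\omega_0\,v_0 .$$
It is an eigenform with eigenvalue $\lambda p^{-k}$, because
$\lambda=p^{k+1}$ when $\varepsilon\neq0$. Let us differentiate the sum,
using~\eqref{MC} and~\eqref{GM}. The terms in $\omega_1$ and $\omega_2$
cancel, and the terms in $\omega_0$ telescope to
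$(-1)^k\omega_0\wedge\theta_{k+1}\,v_0$. Since
$\nabla(\omega_0v_0)=(1+\kappa)\,\omega_0\wedge\omega_1\,v_0$, the form $\Phi$
is closed.

{\em Assume that $\Phi$ is exact,} say $\Phi=\nabla(\sum s_iv_i)$. The
connection $\Sym^kV$ has no non-zero horizontal section over $F$, so this
primitive is unique. It is therefore an eigenvector, and the $s_i$ are
constants. The coefficient of $v_k$ gives
$\theta_0=s_{k-1}\omega_0+\kappa s_k\omega_1$. Evaluating on $\delta$ gives
$s_{k-1}=0$, so $s_k\ne0$. Then $dw$ lies in the span of $dx$ and $dG$, that
is, $w\in L$. We are in case~(c).

{\em Assume that $\Phi$ is not exact.} By Proposition~\ref{prop-HF}, $k=1$ and
$[\Phi]=\sum_{i=1}^rc_i\cl(b_i)$, with $b_i\in\cs^*$ and $c_i\in\cs$. After
regrouping, we may assume that the $c_i$ are linearly independent over $\qs$.
Let us pass to differentials of $F$ over $L$, for which the connection is
trivial, and take the cup product with $\omega_\EE$. From $\Phi$ we obtain a
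multiple of $\theta_0$, which vanishes over $L$. From $\cl(b_i)$ we obtain the
class of $b_i^*\omega_\EE$, up to a common non-zero factor. So
$\sum c_i\,b_i^*\omega_\EE$ is exact.

Let $Y$ be a smooth projective variety over $L$ on which the $b_i$ define a
morphism $Y\to\EE^r$. The above form is regular on $Y$, so it is zero. Hence
$\sum c_i\,{\rm pr}_i^*\omega_\EE$ vanishes on the abelian subvariety
generated by the differences of points of the image. As $\EE$ has no complex
multiplication, the tangent space of this subvariety is spanned by integer
vectors. It is therefore zero, by the independence of the $c_i$. Thus all the
$b_i$ lie in $\EE(L)$. By Lemma~\ref{lem-HK}, one of them is not in $\EE(K)$.
In particular it is not a root of unity, and we are in case~(e). \qed

\bigskip
\noindent{\bf Remarks}\\
1. If a solution of~\eqref{main} is D-algebraic, then it satisfies an
algebraic differential equation of order at most $3$.\\
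2. Taking $G=q$ shows that the B\"ottcher function of an algebraic series is
hypertranscendental, unless this series is toric or modular.\\
3. We have not treated the case $\xi'(0)\ne0$, nor equations that involve
further iterates of $\xi$. For the latter the list must be longer, since
$\sum_{n\in\zs}x^{n^2}$ satisfies an equation of order $2$ with $\xi(x)=x^2$.

\section{A link with walks, trees and means}\label{sec-link}

For several common types of equations, the list of exceptions shrinks or
disappears. We begin with the one we started from. In all statements, $\xi$ is
algebraic of valuation at least $2$, and $G\in\cs((x))$.

\begin{Corollary}\label{cor-linear}
Let $A$ be an algebraic series and let $c\in\cs^*$.

{\rm(i)} If $G(\xi(x))=c\,G(x)+A(x)$, then $G$ is algebraic or
hypertranscendental.

{\rm(ii)} If $G(\xi(x))=A(x)G(x)$, and $G$ is transcendental and D-algebraic,
then $\xi$ is modular and $G\in KE_4^s$ for some $s\in\qs$.
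\end{Corollary}

\begin{proof}
Assume that $G$ is transcendental and D-algebraic, and let $L=K(G)\alg$. The
line $\Omega_{L/K}$ contains a non-zero eigenform, namely $dG$ in (i) and
$dG/G$ in (ii). By Lemma~\ref{lem-basic}, $\Omega_{L/K}\otimes\PP$ has only
one such form, up to a constant. In cases (a)--(e), it is respectively
$$\frac{dj}{\delta j},\qquad\frac{dq}q,\qquad\frac{dw}w,\qquad w\,du,\qquad
w^{-1/2}\,b^*\omega_\EE .$$
In case (a) it is not defined over $L$. In cases (d) and (e), it is defined
over $L$ only if $w\in L$, which is case (c). The forms $dq/q$ and $dw/w$ have
non-zero residues, so they are not exact. This proves (i). In (ii) the
eigenvalue is $1$, so $dG/G$ is a constant multiple of $dw/w$. Comparing
residues shows that this constant is rational.
\end{proof}

So every transcendental solution of~\eqref{knight} is hypertranscendental. In
particular, this holds for the generating function of knight walks ending on
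the $x$-axis, which is not D-finite by~\cite{BMP}.

\begin{Corollary}\label{cor-rational}
Assume that $\xi$ is rational, and that~\eqref{main} has degree $1$ in $G(x)$
or in $G(\xi(x))$. Then $G$ is algebraic or hypertranscendental.
\end{Corollary}

\begin{proof}
The modular polynomials are absolutely irreducible, so the degree of
$\sigma^mj$ over $\cs(j)$, and over $\cs(q)\alg(j)$, is unbounded. If $\xi$
were modular, the degree of $\sigma^mj$ over $\cs(x)$ would be bounded, since
$\cs(\sigma^mx)\subset\cs(x)$. So only case (a) could occur. In that case, if
$\sigma G\in K(G)$, then $\sigma^mj$ has bounded degree over $K(G)$, hence
over $K(j)$. This is a contradiction. If $G\in K(\sigma G)$, the same argument
applies to $\sigma^{-1}$.
\end{proof}

For example, the generating function $B(x)$ of unlabelled non-plane binary
trees, counted by leaves, satisfies $B(x^2)=2B(x)-2x-B(x)^2$. Suppose that it
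is algebraic. Its finite set of non-zero branch points is then closed under
taking square roots, so it is empty, and $B$ is rational. A pole of order $m$
at $z$ gives a pole of order $2m$ at $z^2$, so $B$ is a polynomial, which is
absurd. Hence the generating function of the Wedderburn--Etherington numbers
is hypertranscendental.

Finally, let $M$ and $N$ be two distinct algebraic functions, homogeneous of
degree $1$, analytic and symmetric near $(1,1)$, and equal to $1$ at this
point. The iteration $(a,b)\mapsto(M(a,b),N(a,b))$ converges quadratically
near the diagonal. Its limit is the {\em compound mean\/}
$\mathcal M(a,b)$; see~\cite[Ch.~8]{Borwein} for many examples. Gauss's
arithmetic-geometric mean is essentially the only transcendental one that
satisfies a differential equation.

\begin{Corollary}
The series $\mathcal M(1+x,1-x)$ is algebraic, or hypertranscendental, or of
the form $A(x)\,{\rm AGM}(1,C(x))^s$, with $A$ and $C$ algebraic and $s$
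rational.
\end{Corollary}

\begin{proof}
Evaluate $M$ and $N$ at $(1+x,1-x)$, and put $\xi=(M-N)/(M+N)$. By symmetry,
$\xi=O(x^2)$. The series $G(x)=\mathcal M(1+x,1-x)$ satisfies
$G(x)=\frac12(M+N)\,G(\xi(x))$, so Corollary~\ref{cor-linear}(ii) applies. It
remains to recall Gauss's identity
${\rm AGM}(1,\vartheta_4^2/\vartheta_3^2)=\vartheta_3^{-2}$ for the theta
constants of nome $q$, and to note that $\vartheta_4^2/\vartheta_3^2$ and
$\vartheta_3^8/E_4$ are algebraic over $\cs(j)$.
\end{proof}

\end{document}
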